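\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypotheses}[theorem]{Hypotheses}
\numberwithin{equation}{section}
\def\R{\mathbf R}\def\C{\mathbf C}\def\H{\mathcal H}\def\N{\mathcal N}
\def\A{\mathcal A}\def\cS{\mathcal S}\def\e{\epsilon}\def\vt{\vartheta}
\def\spt{\operatorname{spt}}\def\sing{\operatorname{sing}}
\def\reg{\operatorname{reg}}\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}\def\dist{\operatorname{dist}}

\begin{document}
\setlength\parskip{4pt}
\title[$\delta$-stable codimension 1 integral varifolds]{Regularity of $\delta$-stable codimension 1 integral varifolds for every $\delta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a stationary integral $n$-varifold on a smooth Riemannian $(n+1)$-manifold, with no classical singularities. Wickramasekera proved that if the regular part of $V$ is stable, then the singular set has dimension at most $n-7$. We show that any positive fraction $\delta$ of the stability inequality suffices for a regularity and compactness theory. The singular set has dimension at most $n-n_\delta$, where $n_\delta$ is the least $k\ge3$ with $(k-2)^2\ge4\delta(k-1)$. This is sharp for all $n$ and $\delta>0$; in particular the bound $n-7$ holds as soon as $\delta>4/5$. The range includes $\delta\le(n-2)/n$, where catenoidal necks occur and the sheeting theorem is false.
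\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about how much stability is needed in the regularity theory of minimal hypersurfaces. We answer the following question.

\textit{How large can the singular set of a stationary codimension 1 integral varifold be, if it contains no junction of three or more sheets and its regular part satisfies only a fixed fraction of the stability inequality?}

For $\delta>0$, a minimal hypersurface in $\R^{n+1}$ with second fundamental form $A$ is \emph{$\delta$-stable} if
\[
\delta\int|A|^2\zeta^2\le\int|\nabla\zeta|^2
\]
for all compactly supported $\zeta$. On a manifold we allow a term $\Lambda\int\zeta^2$ on the right. A stationary integral varifold is $\delta$-stable if its regular part is. Nothing is assumed about the size of its singular set.

A point is a \emph{classical singularity} if near it the support consists of three or more embedded $C^{1,\alpha}$ hypersurfaces-with-boundary, which have the same boundary, passing through the point, and are otherwise disjoint. The \emph{$\alpha$-Structural Hypothesis} of \cite{Wic} is the absence of such points. Put
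\[
n_\delta=\min\Big\{k\ge3:\ \frac{(k-2)^2}{4(k-1)}\ge\delta\Big\},\qquad
\begin{array}{c|ccccc}
\delta&(0,\frac18]&(\frac18,\frac13]&(\frac13,\frac9{16}]&(\frac9{16},\frac45]&(\frac45,\frac{25}{24}]\\[2pt]\hline
n_\delta&3&4&5&6&7
\end{array}
\]
Our main result, stated precisely as Theorem~\ref{main}, is the following.

\noindent{\sc Regularity and Compactness Theorem.} \emph{Let $\delta>0$ and $\alpha\in(0,1)$. Let $V$ be a $\delta$-stable integral $n$-varifold on a smooth Riemannian $(n+1)$-manifold, satisfying the $\alpha$-Structural Hypothesis. Then $\sing V$ is empty if $n<n_\delta$, and has Hausdorff dimension at most $n-n_\delta$ otherwise. Mass-bounded families of such varifolds are precompact, and their limits satisfy the same hypotheses.}

\noindent{\sc Corollary.} \emph{For a $\delta$-stable integral $n$-varifold of codimension 1, the following are equivalent: the $\alpha$-Structural Hypothesis; $\H^{n-1}(\sing V)=0$; $\dim_\H\sing V\le n-n_\delta$.}

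For $\delta=1$ the dimension bound is the main theorem of Wickramasekera \cite{Wic}, which extends Schoen--Simon \cite{SS}. Later work allows classical singularities or immersions, see \cite{MW,Bel,MX,WZ}, and keeps $\delta=1$. For $\delta<1$ the closest result is that of Hong, Li and Wang \cite{HLW}, who introduced $n_\delta$. They prove regularity and compactness for two-sided immersions in $\R^{n+1}$, assuming $\delta>(n-2)/n$ and assuming in advance that the singular set has dimension less than $n-4+4/n$. In the embedded setting we remove both assumptions. With no stability or structural hypothesis, the recent preprints \cite{O1,O2} give the sharp bound $n-1$ in Euclidean space. For immersed hypersurfaces in smooth metrics, necks can accumulate at an isolated singular point with a planar tangent cone \cite{DHLS}.

The dimension bound is optimal. The minimal cone in $\R^{k+1}$ over a product of two round spheres has $|A|^2=(k-1)/|X|^2$. By Hardy's inequality it is $\delta$-stable exactly when $\delta\le(k-2)^2/(4(k-1))$. For $k=n_\delta$, its product with $\R^{n-k}$ attains the bound.

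The value $(n-2)/n$ is a real threshold for the earlier methods. For $n\ge3$ the catenoid is $\frac{n-2}n$-stable \cite{TZ}, and its rescalings converge to a double plane. So for $\delta\le(n-2)/n$ the sheeting theorem fails, and the convergence in our theorem need not be smooth. For $\delta=1$, our theorem makes \cite{SS} applicable, which gives the remaining assertions of the theorem in \cite{Wic}: smooth convergence, and discreteness when $n=7$. In the same way it makes \cite{HLW} applicable in $\R^{n+1}$ when $\delta>(n-2)/n$.

Two questions are left open. When $n=n_\delta$ we show in general only that $\sing V$ is countable. We also say nothing about $\delta=0$, where the problem includes that of isolated singularities of embedded minimal surfaces in $\R^3$.

\noindent{\bf Outline of the method.} We induct on density to exclude singular points whose tangent cones have $n-1$ translation symmetries. Near a plane we blow up relative to minimal graphs. Necks leave a defect measure in the limit. The key estimate (Proposition~\ref{neck}) is that the excess mass carried by necks is at most one third of their tilt energy, while for graphs the ratio is one half. Hence a frequency function is monotone, and homogeneous blow-ups have no defect. The blow-ups also yield a Harnack inequality for the thickness of the varifold, which takes the place of sheeting.

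With these tools, a point of the kind to be excluded produces a topological $(n-1)$-disc of singular points. At many points of this disc the varifold approaches a tangent cone at a power rate. We choose such a point with the largest number of distinct half-hyperplanes. Each half-hyperplane then carries a single sheet, and the point turns out to be a classical singularity.

The induction on density and the axiomatic treatment of blow-ups follow \cite{Wic}, although we use none of its theorems. Measure-valued blow-ups, with a frequency made monotone by a one-sided comparison of mass and tilt, come from \cite{O1,O2}; see also \cite{HS}, and \cite{BDF} for the fitting of minimal graphs. We need a strict comparison and prove it differently, using Allard's strong constancy lemma in the manner of \cite{DDG}. Proposition~\ref{homog} adapts arguments from segregation problems \cite{CL,ST}. Several test vector fields and the linear problem of Section~\ref{decay-sec} are Simon's \cite{Sim93}, and the slicing in Lemma~\ref{nogaps} is from \cite{SS}.

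\section{Notation}

Throughout, $n\ge2$. We write $\spt V$ for the support of $\|V\|$, $\reg V$ for its smoothly embedded part, $\sing V$ for the rest, $\Theta$ for the density and $\nu$ for a unit normal. Balls $B_r$ lie in $\R^{n+1}$ or in $\R^n=\R^n\times\{0\}$, according to context, and $\pi$ is the projection to $\R^n$.

We work in rescaled coordinate charts of a smooth manifold $N$, or in $\R^{n+1}$, with mass ratios bounded by a fixed constant. From Section~\ref{coarse} to Section~\ref{decay-sec}, all varifolds are stationary and integral. Along every sequence there, the magnification tends to infinity and the metrics converge smoothly to the Euclidean one. When we blow up at points converging to a fixed point, we use normal coordinates at that point. We call $V$ \emph{$\e$-close} to a Euclidean varifold if their weights are within $\e$ in the dual Lipschitz norm, the magnification is at least $1/\e$, and the metric is within $\e$ of the Euclidean one in $C^2$. After embedding $N$ isometrically we may use monotonicity, the constancy theorem, Allard's theorems, and the mean value and Michael--Simon inequalities \cite{Sim83}.

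A \emph{book} is a stationary integral cone $\sum_{j=1}^pq_j|H_j|$, where $p\ge3$ and the $H_j$ are distinct half-hyperplanes with a common boundary, the \emph{axis}. A stationary integral cone with $n-1$ translation symmetries is a book or a multiple of a hyperplane. Its density lies in $\frac12\mathbf N$.

Fix $\Gamma>0$. We call $V$ \emph{tame} in an open set $U$ if $\H^{n-2}(\sing V\cap U)=0$ and
\[
\int_{B_r(X)\cap\reg V}|A|^2\,d\|V\|\le\Gamma r^{n-2}\qquad\text{whenever }B_{2r}(X)\subset U.
\]

A \emph{disc} for $B_r(X)$ is a minimal graph, with gradient at most 1, over the projection of $B_r(X)$ to some hyperplane. For $X\in\spt V$ the \emph{thickness} of $V$ is
\[
a(X,r)=\inf_{\text{discs }\Sigma}\ \sup_{\spt V\cap B_r(X)}\dist(\cdot,\Sigma).
\]
It is monotone under inclusion of balls.

\section{Statement of the main theorems}

\noindent{\bf The class $\cS$.} Fix $\delta,\Lambda>0$ and $\alpha\in(0,1)$. Let $\cS$ consist of the integral $n$-varifolds $V$ on $N^{n+1}$ with the following properties.
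\begin{itemize}
\item[($\cS$1)] $V$ is stationary.
\item[($\cS$2)] If $U\Subset N$ is a geodesic ball of radius less than $1/\Lambda$ and $\H^{n-2}(\sing V\cap U)=0$, then
\[
\delta\int_{\reg V}|A|^2\zeta^2\,d\H^n\le\int_{\reg V}(|\nabla\zeta|^2+\Lambda\zeta^2)\,d\H^n\qquad\text{for all }\zeta\in C^1_c(\reg V\cap U).
\]
\item[($\cS$3)] $V$ has no $C^{1,\alpha}$ classical singularity.
\end{itemize}

\noindent{\bf Remark.} In a small ball as in ($\cS$2), $\reg V$ is two-sided, since $U\setminus\sing V$ is simply connected. So every stable varifold locally satisfies ($\cS$2) with $\delta=1$.

\begin{theorem}[{\sc Regularity and Compactness Theorem}]\label{main}
If $V\in\cS$, then $\sing V=\emptyset$ when $n<n_\delta$. When $n\ge n_\delta$, $\sing V$ is countably $(n-n_\delta)$-rectifiable, and so has Hausdorff dimension at most $n-n_\delta$. Every sequence in $\cS$ with locally bounded masses has a subsequence converging as varifolds to a member of $\cS$.
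\end{theorem}

Stability enters the next two theorems only through tameness.

\begin{theorem}[{\sc Junction Theorem}]\label{junction}
Let $\Theta_0\in\frac12\mathbf N$ and $\alpha\in(0,1)$. Consider stationary integral varifolds that are tame in $\{\Theta<\Theta_0\}$.
\begin{itemize}
\item[(a)] If such a varifold has a singular point at which one tangent cone is a hyperplane of multiplicity $\Theta_0$, then it has a $C^{1,\alpha}$ classical singularity whose tangent cone is a book of density $\Theta_0$.
\item[(b)] If such varifolds $V_k$ converge to a book of density $\Theta_0$, then the same conclusion holds for $V_k$ when $k$ is large.
\end{itemize}
\end{theorem}

\begin{theorem}[{\sc Harnack Inequality}]\label{harnack}
There are $\e,C>0$, depending only on $n,q,\Gamma$, with the following property. If $V$ is tame in $B_2$, is $\e$-close there to $q|\R^n|$, and $0\in\spt V$, then
\[
a(X,1/400)\le C\,a(0,1/800)\qquad\text{for all }X\in\spt V\cap B_{1/4}.
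\]
\end{theorem}

Theorem~\ref{harnack} is proved in Section~\ref{harnack-sec}, Theorem~\ref{junction} in Sections~\ref{reif-sec}--\ref{decay-sec}, and Theorem~\ref{main} in Section~\ref{final}.

\section{Proper blow-up classes}

Fix $q$ and $C_0$. On an open set $\Omega\subset\R^n$ consider a function $v\in W^{1,2}_{\rm loc}(\Omega;\R^q)$, a positive semidefinite matrix-valued Radon measure $\Xi$, a signed Radon measure $s$, and a relatively closed set $K$. Put
\[
u=|v|,\qquad M=\sum_jDv_j\otimes Dv_j\,dx+\Xi,\qquad S(z,r)=\sup_{B_r(z)}u.
\]
Let $\phi(t)=(1-t^2)_+^4$ and $\psi(t)=-\phi'(t)/t$. For $B_r(z)\Subset\Omega$, with $\phi,\psi$ evaluated at $|x-z|/r$, define
\begin{gather*}
H=r^{-n}\!\int\psi u^2,\qquad J=r^{2-n}\!\int\phi\,d\tr M,\qquad F=J+r^{2-n}\!\int\phi\,ds,\\
R=r^{-n}\!\int\psi\,dM(x-z,x-z).
\end{gather*}
We call $(v,\Xi,s,K)$ a \emph{proper blow-up} if:
\begin{itemize}
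\item[(B1)] $v_1\le\dots\le v_q$, $\ \sum v_j=0$, and $-C_0\tr\Xi\le s\le0$.
\item[(B2)] $\Delta u^2=2\tr M$ and $\dv\big((\tr M+s)\,\mathrm{Id}-2M\big)=0$.
\item[(B3)] $F(z,r)\ge H(z,r)$ whenever $z\in K$.
\item[(B4)] $|\Delta v_j|(B_r(x))^2\le C_0r^{n-2}|s|(B_r(x))$ whenever $B_{4r}(x)\subset\Omega\setminus K$.
\end{itemize}

\begin{lemma}\label{zero}
Assume only {\rm(B2)}, {\rm(B3)} and $|s|\le C_0\tr\Xi$. Then $u$ is subharmonic, its upper semicontinuous representative vanishes on $K$, and $\tr\Xi(K)=0$.
\end{lemma}
\begin{proof}
Let $w$ be a mollification of $u^2$, and $\Xi'$ the same mollification of $\Xi$. By (B2) and Cauchy--Schwarz, $\Delta\sqrt{w+\e^2}\ge\tr\Xi'/\sqrt{w+\e^2}$. So $u$ is subharmonic, and locally the open set $\{u<\e\}$ has $\tr\Xi$-measure $O(\e)$. Also (B2) gives $rH'=2J$, so $\liminf_{r\to0}J=0$. At $z\in K$ we have $H\le F\le CJ$, whence $u(z)=0$.
\end{proof}

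In particular $cS(z,r/2)^2\le H(z,r)\le CS(z,r)^2$. By (B2), a local bound on $u$ bounds $M$ and $s$ locally. So a locally bounded sequence of proper blow-ups has a subsequence along which $v$ converges in $L^2_{\rm loc}$, $M$ and $s$ converge weakly, and $K$ converges locally in the Hausdorff sense. The limit is proper, because weak convergence of $Dv$ can only increase $\Xi$. The class is invariant under translations, dilations and $(v,\Xi,s)\mapsto(cv,c^2\Xi,c^2s)$. The \emph{normalized rescaling} at $(z,r)$ is $v(z+r\,\cdot)/\sqrt{H(z,r)}$.

Test (B2) with $\phi$ and with $\phi\cdot(x-z)$. This gives $J=r^{-n}\int\psi\,v\cdot D_{x-z}v$ and
\[
rH'=2J,\qquad rF'=2(F-J)+2R,\qquad J^2\le HR.
\]
Hence, with $\N=F/H$ and $I=J/H$,
\begin{equation}\label{weiss}
\big(r^{-2}(F-H)\big)'=2r^{-3}(R-2J+H)\ge0,\qquad r\N'\ge2(I-1)(I-\N).
\end{equation}
If $z\in K$, then $1\le\N\le I$, and so $r\N'\ge2(I-\N)^2$. Since $rH'/H=2I$, Cauchy--Schwarz gives, for $l=\log(r_2/r_1)>0$,
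\begin{equation}\label{growth}
2\N(r_1)\,l\le\log\frac{H(r_2)}{H(r_1)}\le2\N(r_2)\,l+\sqrt{2\N(r_2)\,l}.
\end{equation}
Thus if $H(z,\cdot)$ is positive at one radius, it is positive at all smaller radii. In that case the normalized rescalings at $z$ subconverge as $r\to0$ to a proper blow-up on $\R^n$ with $\N(0,\cdot)$ constant.

A \emph{crossing} is a proper blow-up with $\Xi=s=0$, $u=|x\cdot e|$ and $K=e^\perp$, for some $e\ne0$.

\begin{proposition}\label{homog}
There is $\beta_0\in(0,1)$ with the following property. Let a nonzero proper blow-up on a ball centred at $0\in K$ have $\N(0,\cdot)\equiv\gamma$.
\begin{itemize}
\item[(a)] Some sequence of its normalized rescalings at points of $K$ converges to a crossing.
\item[(b)] If $\gamma\le1+\beta_0$, then $\gamma=1$ and it is a crossing.
\end{itemize}
Consequently {\rm(a)} holds for every nonzero proper blow-up on a ball centred at a point of $K$.
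\end{proposition}
\begin{proof}
Equality in \eqref{weiss} gives $I=\gamma$, $s=0$ and $R-2\gamma J+\gamma^2H=0$. So $v$ is homogeneous of degree $\gamma$. By (B4) it is harmonic off $K$, so $\Xi=0$ by (B2) and Lemma~\ref{zero}. Extend $v$ homogeneously to $\R^n$. Since $s=0$, the frequency is monotone at every centre, so $u$ vanishes on no open set. The maximum principle for $v_q-v_1$ now shows $K=\{u=0\}$. For $z\in K$ we have $1\le\N(z,r)\le\N(z,\infty)=\gamma$. Hence $u\le C\dist(\cdot,K)$ locally, and $v$ is locally Lipschitz.

Suppose $K$ is a subspace along which $v$ is invariant. If it had codimension at least 2, then $v$ would be harmonic everywhere, and so zero. Thus $K$ is a hyperplane and $v$ is linear on each side. By (B2), $|Dv|$ is the same on both sides, so we have a crossing.

If $K$ is not such a subspace, blow up at a point of $K$ outside the subspace of translation symmetries. The limit is homogeneous and has one more symmetry. Repeating this proves (a). If $\gamma=1$, then $v$ is homogeneous about every point of $K$, so $K$ is such a subspace already.

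Now let $\gamma$ be close to 1. By compactness, every normalized rescaling at a point of $K$ is close to a crossing. By Reifenberg's theorem \cite{Rei}, $K$ is a topological hypersurface dividing $\R^n$ into two cones. On each of them, the differences $v_{j+1}-v_j$ are nonnegative homogeneous harmonic functions vanishing on the boundary. They are proportional, since the first Dirichlet eigenvalue of the link is simple. So $u$ is harmonic off $K$. Let $\tilde u$ be $u$ on one side and $-u$ on the other.

Suppose a smooth $f$ with $\Delta f<0$ touches $\tilde u$ from above at $z\in K$. If $Df(z)=0$, closeness to crossings gives $S(z,r)\le2\sup_{B_r(z)}\tilde u\le Cr^2$. This contradicts \eqref{growth}, since $\gamma<2$. If $Df(z)\ne0$, then $S(z,r)\ge cr$, so $\N(z,0+)=1$. All limits of $\tilde u(z+r\,\cdot)/r$ are then linear, hence equal to $Df(z)\cdot x$. This contradicts Hopf's lemma for $f-\tilde u$ in a ball contained in $\{f<0\}$ and touching $z$. The same argument applies to $-\tilde u$. So $\tilde u$ is harmonic, $\gamma$ is an integer, and $\gamma=1$.
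\end{proof}

We call $K$ \emph{$\eta$-flat} in $B_r(z)$ if $K\cap B_r(z)$ is within Hausdorff distance $\eta r$ of a flat $(n-1)$-dimensional ball with centre $z$ and radius $r$.

\begin{corollary}\label{persist}
Given $\beta\in(0,\beta_0/3)$ and $\eta,C_1>0$, the following holds for all large $L$. Let a proper blow-up on $B_{1/2}$ have $0\in K$ and $0<S(0,1/2)\le C_1L^{1+\beta}S(0,2/L)$. Then for every $z\in K\cap B_{2/L}$, the set $K$ is $\eta$-flat in $B_r(z)$ for all $r\le1/L$, and
\[
0<S(z,2/L)\le C_1^{-1}L^{1+\beta}S(z,1/(2L^2)).
\]
\end{corollary}
\begin{proof}
Take a sequence with $L\to\infty$. We have $H(0,1/4)\le CL^{2+2\beta}H(0,4/L)$, and $H(0,L^{-1/2})\ge cLH(0,4/L)$ by \eqref{growth}. So \eqref{growth} gives $\N(0,L^{-1/2})\le1+3\beta$. Between $L^{-3/4}$ and $L^{-1/2}$ there is an interval of radii, with ratio tending to infinity, on which $\N$ varies by $o(1)$. Rescaling there and using Proposition~\ref{homog}(b), we find $\N(0,L^{-3/4})\to1$. Hence the normalized rescalings at $(0,1/L)$ subconverge to a crossing, and $\N(z,4/L)\to1$ uniformly in $z$. Flatness follows from monotonicity and Proposition~\ref{homog}(b). Finally \eqref{growth} gives $H(z,4/L)\le L^{2+o(1)}H(z,1/(2L^2))$.
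\end{proof}

\begin{lemma}\label{reflect}
Let a proper blow-up on $B_1\cap\{x_n>0\}$ have $K=\emptyset$, and let $u\to0$ locally uniformly at $\{x_n=0\}$. Then its even reflection, with $K=\{x_n=0\}$, is a proper blow-up on $B_1$.
\end{lemma}
\begin{proof}
By subharmonicity, $u\le Cx_n$ locally. By (B2), $M$ and $s$ then have bounded averages on each ball $B_{x_n/4}(x)$. For $z$ on the flat boundary, Green's formula on half-balls gives
\[
\frac d{dr}\Big(r^{-n-1}\int_{\partial B_r^+(z)}ux_n\Big)=r^{-n-1}\int_{B_r^+(z)}x_n\,\Delta u\ge0.
\]
So every limit of $u(z+r\,\cdot)/r$ as $r\to0$ is harmonic. Being at most $Cx_n$, it equals $cx_n$. For this limit (B2) gives $\tr M=|Du|^2$. Since $M\ge Du\otimes Du+\Xi$, it has $\Xi=s=0$ and $M=c^2e_n\otimes e_n$. Therefore $r^{-2}(F-H)(z,r)\to0$. Also, by dominated convergence in $z$, locally $|M_{in}|(\{x_n<\sigma\})=o(\sigma)$ for $i<n$.

By symmetry it suffices to test (B2) with even functions and with fields whose last component is $O(x_n)$. Cut these off in $\{x_n<\sigma\}$. The estimates above show that the errors tend to 0 with $\sigma$. So (B2) holds, and (B3) follows from \eqref{weiss}.
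\end{proof}

\section{Lipschitz approximation and coarse blow-ups}\label{coarse}

Let $\vt$ be the sine of the angle between the tangent plane of $V$ and the horizontal.

\begin{lemma}[{\cite{Alm,Men}}]\label{LA}
There is $\xi_0=\xi_0(n,q)>0$ with the following property. Let $V$ be $\xi_0$-close to $q|\R^n|$ in $B_4$. Then there are functions $u_1\le\dots\le u_q$ on $B_1$, with Lipschitz constants at most $1/4$ and bounded by the height of $\spt V$, and a set $Z\subset B_1$, such that $V=\sum|\operatorname{graph}u_j|$ over $B_1\setminus Z$ and
\[
\H^n(Z)+\|V\|(\pi^{-1}Z)\le C\|V\|(B_4\cap\{\vt>\xi_0\}).
\]
\end{lemma}

Indeed, the cited approximation bounds the left side by the mass of the set of points about which some ball has mean tilt above a fixed threshold. In such a ball, $\{\vt>\xi_0\}$ carries a fixed fraction of the mass, and Besicovitch's theorem gives the stated form. This form is unaffected by $C^1$-small changes of coordinates.

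In the rest of this section and in the next two, $\Omega\subset\R^n$ is convex and open, and $V_k\to q|\Omega|$ in a neighbourhood of $\Omega$. All graphs considered converge smoothly to $\Omega$.

\begin{lemma}\label{discs}
Let $b_k\to0$ and $\Omega'\Subset\Omega$. The following hold over $\Omega'$ for large $k$.
\begin{itemize}
\item[(a)] Suppose $\spt V_k$ lies within $b_k$ of a graph $\Sigma_k$. Then Lemma~\ref{LA} applies, after rescaling, about every point of $\Sigma_k$ at every small scale $r\ge Cb_k$. In particular $\spt V_k$ is $Cb_k$-dense in $\Sigma_k$.
\item[(b)] A graph with mean curvature $O(b_k)$ in $C^1$ is within $O(b_k)$ of a minimal graph in $C^2$.
\item[(c)] If $a(X,r)\le b_k$ for a fixed $r$ and all $X\in\spt V_k$, then $\spt V_k$ lies within $O(b_k)$ of one minimal graph.
\end{itemize}
\end{lemma}
\begin{proof}
(a) At these scales the relative height is small. By compactness and constancy, $V_k$ is close to an integer multiple of the plane. The integer is continuous in $r$, so it is $q$.

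(b) Apply the inverse function theorem to the Dirichlet problem on a smooth intermediate domain.

(c) Cover by finitely many smaller balls. By (a), their discs differ by $O(b_k)$ on overlaps. By elliptic estimates they differ by $O(b_k)$ in $C^3$. Patch them by a partition of unity and apply (b).
\end{proof}

\begin{lemma}\label{tilt}
Let $\e$ be small and let the metric be $\e$-close to the Euclidean one. Suppose that $X\in\spt V$, that $\spt V\cap B_r(X)$ lies within $\e r$ of a hyperplane $P\ni X$, and that $\sum_{i=0}^Ia(X,2^{-i}r)/(2^{-i}r)\le\e$. Then $\spt V\cap B_\rho(X)$ lies within $C\e\rho$ of $P$ for $2^{-I}r\le\rho\le r$.
\end{lemma}
\begin{proof}
Let $\rho h(\rho)$ be the least height of $\spt V\cap B_\rho(X)$ over a hyperplane through $X$. While $h(\rho)$ is small, Lemma~\ref{discs}(a) shows that in $B_{\rho/2}(X)$ a nearly optimal disc lies within $C(\rho h(\rho)+a(X,\rho))$ of that hyperplane. Interior $C^2$ estimates give
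\[
h(\lambda\rho)\le C\lambda h(\rho)+C_\lambda\big(a(X,\rho)/\rho+\e\rho\big).
\]
Choose a dyadic $\lambda$ with $C\lambda\le1/2$. Then $\sum_ih(\lambda^ir)\le C\e$ over the given range. This sum also bounds the total rotation of the hyperplanes.
\end{proof}

\begin{theorem}\label{blowup}
Let $V_k$ be tame outside closed sets $K_k\subset\{\Theta\ge q\}$, and let $0<E_k\to0$. Suppose that over each compact subset of $\Omega$, $\spt V_k$ lies within $O(E_k)$ of a minimal graph. Then along a subsequence there is a proper blow-up on $\Omega$, with $K=\lim K_k$, having the following properties.
\begin{itemize}
\item[(a)] If $\spt V_k\ni X_k\to x$ and $B_{2r}(x)\Subset\Omega$, then
\[
cS(x,r)\le\liminf a(X_k,r)/E_k\le\limsup a(X_k,r)/E_k\le CS(x,2r).
\]
\item[(b)] If $B_{20r}(x)\subset\Omega\setminus K$ and $|y-x|\le2r$, then $S(x,2r)\le CS(y,r/10)$.
\end{itemize}
The constants $c,C,C_0$ depend only on $n,q,\Gamma$.
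\end{theorem}

We construct the blow-up here and verify its properties in the next two sections. By compactness of proper blow-ups it suffices to work on relatively compact subdomains. We write $E=E_k$.

\noindent{\bf Coordinates.} Translate the boundary values of the minimal graph vertically and solve the Dirichlet problem. This gives a foliation by minimal graphs $\{t=\text{const}\}$, with the given graph as $\{t=0\}$. Choose coordinates $x$ on this leaf in which its area form is $dx$, and extend them along the orthogonal trajectories. Since the leaves are minimal,
\[
g=\varrho^2dt^2+g_{ij}\,dx^idx^j,\qquad\det(g_{ij})=1,
\]
and $\kappa=\|g-g_{\rm Euc}\|_{C^2}\to0$. We measure $\vt$ relative to the leaves, and put $\pi(x,t)=x$. Let $\nu^a,\nu_a$ be the vector and covector components of $\nu$, where $a,b$ run over all coordinates and $i,j$ over the horizontal ones.

For a vector field $Y$ we have $\dv_VY=\dv_gY-\frac12(\mathcal L_Yg)(\nu,\nu)$. The first term contains $Y(\log\varrho)$ and the second contains $(1-\vt^2)Y(\log\varrho)$. Therefore
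\begin{equation}\label{div}
\dv_VY=\partial_aY^a-\nu_a\nu^b\partial_bY^a+O(\kappa|Y|\vt^2).
\end{equation}
The error is quadratic in the tilt, so no relation between $\kappa$ and $E$ is needed. Taking $Y=(t-t_0)\zeta^2\partial_t$ and $Y=\varrho^{-2}\partial_t$ gives
\begin{equation}\label{cacc}
\int\zeta^2\vt^2\,d\|V_k\|\le C\int(t-t_0)^2|D\zeta|^2\,d\|V_k\|,\qquad|\Delta_{V_k}t|\le C\kappa\vt.
\end{equation}

\noindent{\bf The limit.} Define the measures
\begin{gather*}
m_k=E^{-2}(\pi_\#\|V_k\|-q\,dx),\qquad M_k=E^{-2}\pi_\#\big((\nu_i\nu_j)\|V_k\|\big),\qquad s_k=2m_k-\tr M_k,\\
\tau_k^\xi=E^{-2}\pi_\#\big(1_{\{\vt>\xi\}}\|V_k\|\big).
\end{gather*}
By \eqref{cacc}, $M_k$ and $\tau_k^\xi$ are locally bounded. Let $q_k(x)$ count the points over $x$ with multiplicity. The Jacobian of $\pi$ on $V_k$ is $\sqrt{1-\vt^2}$, so
\begin{equation}\label{sk}
|s_k|\le2E^{-2}|q_k-q|\,dx+E^{-2}\pi_\#\big((\vt^4+C\kappa\vt^2)\|V_k\|\big).
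\end{equation}
Apply Lemma~\ref{LA} at scale $CE$, as Lemma~\ref{discs}(a) allows. For every interior Borel set $U$ this gives
\begin{equation}\label{count}
E^{-2}\int_U|q_k-q|\le C\tau_k^{\xi_0}\big(\{\dist(\cdot,U)<CE\}\big).
\end{equation}
So along a subsequence these measures have weak limits $m,M,s,\tau^\xi$, for $\xi=\xi_0$ and for rational $\xi$.

The exceptional sets in Lemma~\ref{LA} have measure and mass $O(E^2)$. Hence the functions $u_j/E$ subconverge, in $L^2$ and weakly in $W^{1,2}$, to ordered functions $v_j$. Lower semicontinuity, applied to the part of the graphs where $\vt\le\xi$, shows that $\Xi=M-\sum Dv_j\otimes Dv_j\,dx$ is nonnegative. It also shows that $\tr\Xi$ dominates the limiting tilt energy of $\{\vt>\xi\}$, for every $\xi$. Using $\vt^4\le\xi^2\vt^2+\vt^21_{\{\vt>\xi\}}$ in \eqref{sk}, together with \eqref{count}, and letting $\xi\to0$, we get
\begin{equation}\label{sbound}
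|s|\le C\tr\Xi.
\end{equation}

Take $Y=\zeta(x)\partial_t$ in \eqref{div} and divide by $E$. In the limit, $\bar v=q^{-1}\sum v_j$ is harmonic. So the graph $t=E\bar v(x)$ has mean curvature $o(E)$, and by Lemma~\ref{discs}(b) it is within $o(E)$ of a minimal graph. We repeat the construction with this graph as $\{t=0\}$. The new height is $t-E\bar v+o(E)$ on $\spt V_k$, so now $\sum v_j=0$.

\section{Properties of coarse blow-ups: Part I}

Tameness is not used in this section. Taking $Y=t\zeta(x)\partial_t$ and $Y=Y^i(x)\partial_i$ in \eqref{div}, and dividing by $E^2$, gives the two identities of (B2). In the first, the exceptional sets and the cubic terms contribute $O(E^3)$.

By \eqref{cacc}, $\Delta_{V_k}t^2\ge-C\kappa^2t^2$. The mean value inequality gives
\begin{equation}\label{sup}
\limsup_k E^{-1}\sup_{\spt V_k\cap\pi^{-1}B_{3r/2}(x)}|t|\le CS(x,2r).
\end{equation}
This is the upper bound in Theorem~\ref{blowup}(a). For the lower bound, note that nearly optimal discs converge to the horizontal plane. So $u_q-u_1\le3a(X_k,r)$ on compact subsets of $B_r(x)$, off the exceptional set.

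\begin{lemma}
Property {\rm(B3)} holds.
\end{lemma}
\begin{proof}
Let $K_k\ni Z_k\to z$. Translate $(x,t)$ so that $Z_k=0$; this replaces $v_j$ by $v_j-c$ for some constant $c$. After a unimodular linear change of $x$ and a scaling of $t$, both tending to the identity, $g$ is Euclidean at 0. Put $X=(x,t)$, $p=\nu_aX^a$ and $\tilde p=\sum_a\nu^aX^a$. Since $g$ is block diagonal, $|p-\tilde p|\le C\kappa|X|(|t|+|X|\vt)$.

Let $G(r)=r^{-n}\int\phi(|X|/r)\,d\|V_k\|$. Use $Y=\phi(|X|/r)X$ in \eqref{div}, and then \eqref{cacc}:
\begin{align*}
rG'(r)&=r^{-n-2}\int\psi(|X|/r)\,p\tilde p+O\Big(\kappa r^{1-n}\int_{B_r}\vt^2\Big)\\
&\ge cr^{-n-2}\int_{B_{r/2}}p^2-C\kappa r^{-n-1}\int_{B_{2r}}t^2.
\end{align*}
Since $\Theta(0)\ge q$, we have $G(0+)\ge q\omega$, where $\omega=\int_{\R^n}\phi(|x|)\,dx$. Integrating up to a fixed small radius $r$,
\[
G(r)-q\omega\ge c\int_{B_{r/4}}\frac{p^2}{|X|^{n+2}}-C\kappa\int_{B_{2r}}\frac{t^2}{|X|^{n+1}}.
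\]
By \eqref{div}, the field $t^2|X|^{-n-1}X$ has divergence
\[
|X|^{-n-1}\Big(t^2+(n+1)t^2\frac{p\tilde p}{|X|^2}-2t\nu^tp+O(\kappa t^2)\Big)\ge|X|^{-n-1}\big(\tfrac12t^2-Cp^2\big).
\]
Its singularity at 0 is removable by a cutoff. Cutting it off also outside $B_{r/4}$ gives
\[
\int_{B_{2r}}\frac{t^2}{|X|^{n+1}}\le C\int_{B_{r/4}}\frac{p^2}{|X|^{n+1}}+C_rE^2.
\]
Therefore $G(r)-q\omega\ge-C_r\kappa E^2$.

Expand $\phi(|X|/r)$ in $t^2$. The limit of $2r^2E^{-2}(G(r)-q\omega)$ is $F-r^{-n}\int\psi\sum_j(v_j-c)^2$. This is at most $F-H$, because $\sum v_j=0$. So (B3) holds for small $r$, and by \eqref{weiss} for all $r$.
\end{proof}

By \eqref{sbound} and Lemma~\ref{zero}, $|s|(K)=0$. All that remains of Theorem~\ref{blowup} concerns $\Omega\setminus K$.

\section{Properties of coarse blow-ups: Part II}

On compact subsets of $\Omega\setminus K$, the measures $\A_k=\pi_\#(|A|^2\|V_k\|)$ subconverge to a measure $\A$. By tameness, $\A(B_r(x))\le Cr^{n-2}$ whenever $B_{4r}(x)\subset\Omega\setminus K$. Note that $|\nabla\vt|\le C(|A|+\kappa)$ on $\reg V_k$.

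We use Allard's strong constancy lemma \cite{All,DDG}: \emph{let $p_i\ge0$ be bounded in $L^1(\R^d)$ and supported in a fixed ball, and let $Dp_i=\dv X_i+b_i$, with $X_i\to0$ in $L^1$ and $b_i$ bounded in $L^1$. Then $\{p_i\}$ is precompact in $L^1$.}

\begin{proposition}\label{neck}
On $\Omega\setminus K$ we have $s\le-\frac13\xi^2\tau^\xi$.
\end{proposition}
\begin{proof}
Work in a ball $B$ with $20B\subset\Omega\setminus K$. Let
\[
Z^\eta=\{x\in2B:\tr M_k(B_E(x))\ge\eta E^{n-2}\},\qquad G^\eta=\{\dist(\cdot,Z^\eta)<E/\eta\}.
\]
These sets depend on $k$, and they increase as $\eta$ decreases.

\emph{Step 1: only necks of size $E$ matter.} Let $x\in2B\setminus Z^\eta$. Let $f(\vt)$ vanish for $\vt\le\xi/2$ and equal 1 for $\vt\ge\xi$. Let $\zeta$ be a cutoff between $B_{E/2}(x)$ and $B_E(x)$. The set where $f(\vt)\zeta\ne0$ has mass at most $C_\xi\eta E^n$. The Michael--Simon inequality holds for this function, since $\H^{n-1}(\sing V_k)=0$ here. With H\"older's inequality it gives
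\[
\int f(\vt)\zeta\,d\|V_k\|\le C_\xi\eta^{1/n}\int_{\pi^{-1}B_E(x)\cap\{\vt>\xi/2\}}(E|A|+1)\,d\|V_k\|.
\]
Hence $\tau_k^\xi(B_{E/2}(x))\le C_\xi\eta^{1/n}(\A_k+\tr M_k)(B_E(x))$. Integrate in $x$ and use \eqref{sk} and \eqref{count}. We obtain
\[
\lim_{\eta\to0}\limsup_k\,(|s_k|+\tau_k^\xi)(B\setminus G^\eta)=0.
\]
Let $\mu_k$ be the restriction of the pair $(m_k,M_k)$ to $G^{\eta_k}$. Choose a subsequence, and let $\eta_k\to0$ so slowly that
\begin{equation}\label{slow}
\lim_{\eta\to0}\limsup_k|\mu_k|(\R^n\setminus G^\eta)=0.
\end{equation}
Let $(m',M')$ be the weak limit of $\mu_k$. In $B$ we have $s=2m'-\tr M'$ and $\xi^2\tau^\xi\le\tr M'$. It therefore suffices to prove $\ell(m',M')\le0$ in $B$, where $\ell(m,M)=3m-\tr M$. Suppose instead that $\int\zeta\,d\ell(m',M')>0$ for some $\zeta\in C_c(B)$ with $0\le\zeta\le1$.

\emph{Step 2: the necks are thin.} We claim that for each $I$, all large $k$ and all $y\in3B$,
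\begin{equation}\label{kato}
\sum_{i=0}^I(2^iE)^{2-n}\tr M_k(B_{2^iE}(y))\le C,
\end{equation}
with $C$ independent of $I$. Rescale by $E$ and pass to a limit. It is then enough to bound $\sum_i2^{i(2-n)}\int_{\pi^{-1}B_{2^i}}\vt^2$ for a Euclidean stationary varifold in a slab $|t|\le C$, with bounded mass ratios.

Take a radial bump function $\chi\ge0$ supported in $B_2$, and put $\chi_r=r^{-n}\chi(\cdot/r)$. Then $\chi_{2r}-\chi_r=\Delta h_r$, where $h_r=r^{2-n}h_1(\cdot/r)\ge0$ is supported in $B_{4r}$ and $h_r\ge cr^{2-n}$ on $B_r$. By $\Delta_Vt^2=2\vt^2$ and \eqref{cacc},
\[
2\int h_r\vt^2=\int t^2\big(\Delta h_r-D^2h_r(\nu,\nu)\big)\le\int t^2\chi_{2r}-\int t^2\chi_r+Cr^{-2}.
\]
The sum over $r=2^i$ telescopes, which proves \eqref{kato}.

\emph{Step 3: choice of a ball.} For a smooth compactly supported probability density $\chi$, consider $\liminf_k\|\mu_k*\chi_E\|_{L^1}$. Let $a_*$ be the infimum of this quantity over $\chi$. Fix $\e>0$. Choose $\chi$ and a subsequence such that $f=\mu_k*\chi_E$ has $\|f\|_{L^1}\le a_*+\e$.

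By \eqref{slow} there are $\eta$ and $\rho\ge1$ such that the $\rho E$-neighbourhood $Y$ of $Z^\eta$ carries all but $\e$ of $\int|f|$. Put $\e'=\e\eta\rho^{2-n}$. By \eqref{kato}, a given $y$ violates
\begin{equation}\label{thin}
\tr M_k(B_{4RE}(y))\le\e'(RE)^{n-2}
\end{equation}
for at most $C/\e'$ of the dyadic numbers $R$ in any fixed finite range. Average over a long range. After passing to a subsequence, we find a fixed $R\ge2\rho$ such that $Y'=\{y\in Y:\eqref{thin}\text{ holds}\}$ carries all but $2\e$ of $\int|f|$.

Write $\langle\cdot\rangle_x$ for the mean over $B_x=B_{RE}(x)$, and $\langle\cdot\rangle_x'$ for the mean over $\frac12B_x$. The function $\langle f\rangle_x$ is the convolution of $\mu_k$ with another admissible kernel. So $\int|\langle f\rangle_x|\,dx\ge a_*-\e$ for large $k$. Hence
\[
b(x)=\langle|f|\rangle_x-|\langle f\rangle_x|+\langle|f|1_{\R^n\setminus Y'}\rangle_x\ge0\qquad\text{satisfies}\qquad\int b\le4\e.
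\]
On the other hand $\int\zeta\,\ell(\langle f\rangle'_x)\,dx\to\int\zeta\,d\ell(m',M')>0$. So there is $c>0$, independent of $\e$, such that for small $\e$ and large $k$ some $x\in B$ satisfies
\begin{equation}\label{choice}
\ell(\langle f\rangle'_x)>c\langle|f|\rangle_x+\e^{-1/2}b(x).
\end{equation}
In particular $b(x)\le C\sqrt\e\,\langle|f|\rangle_x$, and $B_x$ meets $Y'$. This has two consequences.

First, since $\eta_k\to0$, for large $k$ we have $f=(m_k,M_k)*\chi_E$ on $B_x$. Put $\mathcal T(m,M)=m\,\mathrm{Id}-M$. Then \eqref{div} gives $\dv\mathcal T(f)=\dv X+b'$ on $B_x$, with $|X|+|b'|\le C\kappa|f|$.

Second, by \eqref{thin} and the definition of $Z^\eta$, the set $Y\cap B_x$ is covered by at most $\e'\eta^{-1}R^{n-2}$ balls of radius $3\rho E$. If $n=2$ this number is less than 1, which is a contradiction. If $n\ge3$, rescale $B_x$ to $B_1$. Then the projection of $Y\cap B_1$ to any $(n-2)$-plane has measure at most $C\e$.

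\emph{Step 4: the contradiction.} Normalize so that $\int_{B_1}|f|=1$, and let $\e\to0$ with $k=k(\e)$ large. Since $|\int_{B_1}f|\to1$, along a subsequence $\|f-|f|e\|_{L^1(B_1)}\to0$ for a constant unit vector $e=(m_0,M_0)$ with $M_0\ge0$. By \eqref{choice}, $\int_{B_{1/2}}|f|\ge c$ and $3m_0>\tr M_0$. So at most two eigenvalues of $M_0$ equal $m_0$, and the range of $\mathcal T(e)$ contains an $(n-2)$-plane $P$.

The equation for $\mathcal T(f)$ now shows that each derivative of $|f|$ along $P$ has the form $\dv X+b'$, with $X,b'\to0$ in $L^1$. Multiply $|f|$ by a cutoff equal to 1 on $B_{1/2}$, and integrate along $P^\perp$. By the strong constancy lemma, the resulting functions on $P$ are precompact in $L^1$. Their integrals are at least $c$. But all except $o(1)$ of their mass lies in sets of measure at most $C\e$. This is impossible.
\end{proof}

Proposition~\ref{neck}, \eqref{sbound} and $|s|(K)=0$ give (B1).

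\begin{lemma}\label{sheets}
Let $\tau=\tau^{1/3}$. For Borel sets $U\Subset\Omega\setminus K$ we have $|\Delta v_j|(U)^2\le C\A(U)\tau(U)$. Moreover $\tau\le Cu^2\A$ on $\Omega\setminus K$.
\end{lemma}
\begin{proof}
We construct a function on $V_k$ that selects the $j$th sheet. Let $0\le f\le1$ be smooth, with $f(\vt)=1$ for $\vt\le1/2$ and $f(\vt)=0$ for $\vt\ge3/4$. Over $x\notin\pi(\sing V_k)$ there are finitely many points with $\vt\le3/4$. List them by height as $X_1,X_2,\dots$. Put $w_i=\Theta(X_i)f(\vt(X_i))$ and
\[
\chi_j(X_i)=\text{length of }[w_1+\dots+w_{i-1},\,w_1+\dots+w_i]\cap[j-1,j],
\]
and put $\chi_j=0$ elsewhere. The $X_i$ continue locally as disjoint smooth graphs, so $\chi_j$ is locally Lipschitz. Also $\sum_i\chi_j(X_i)\le1$ and $\sum_i|D_x\chi_j(X_i)|\le3\sum_i|D_xw_i|$. Off the exceptional set of Lemma~\ref{LA}, $\chi_j$ is the indicator of the graph of $u_j$.

Test $\Delta_{V_k}t=O(\kappa\vt)$ on $\reg V_k$ with $\chi_j\zeta(x)$. The closed set $\pi(\sing V_k)$ is $\H^{n-1}$-null, so it can be removed by cutoffs in $x$ whose gradients tend to 0 in $L^1$. Thus
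\[
\Big|\int\chi_j\nabla t\cdot\nabla\zeta\,d\H^n\Big|\le C\int_{\{\vt\ge1/2\}}|\zeta||A|\,d\|V_k\|+o(E).
\]
Divide by $E$ and use Cauchy--Schwarz. In the limit, $|\int Dv_j\cdot D\zeta|^2\le C\int|\zeta|\,d\A\int|\zeta|\,d\tau$. This is the first assertion.

Now let $f(\vt)$ be 0 for $\vt\le1/4$ and 1 for $\vt\ge1/3$. Testing the same equation with $tf^2\zeta^2$ gives
\[
\int f^2\zeta^2\vt^2\,d\|V_k\|\le C\int t^2\zeta^2|A|^2\,d\|V_k\|+o(E^2).
\]
Divide by $E^2$, and use \eqref{sup} on small balls and the upper semicontinuity of $u$.
\end{proof}

Lemma~\ref{sheets} and Proposition~\ref{neck} give (B4). It remains to prove Theorem~\ref{blowup}(b). The function $w=v_q-v_1$ is comparable to $u$, and $|\Delta w|\le Cu\A$ by Lemma~\ref{sheets}. The measure $\Delta w$ lies in $W^{-1,2}_{\rm loc}$, so we may test it with the quasicontinuous representative of $\zeta^2/(w+\e)$. This gives
\[
\int\zeta^2|D\log(w+\e)|^2\le C\int|D\zeta|^2+C\int\zeta^2\,d\A.
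\]
Hence $\log(u+\e)$ has bounded mean oscillation in $B_{4r}(x)$, with a bound depending only on $n,q,\Gamma$. By the John--Nirenberg inequality, for some $p>0$ the $L^p$ mean of $u$ on $B_{3r}(x)$ is at most $CS(y,r/10)$. As $u$ is subharmonic, this mean bounds $S(x,2r)$ up to a constant. Theorem~\ref{blowup} is proved.\qed

\section{The Harnack Inequality}\label{harnack-sec}

\begin{proof}[Proof of Theorem~\ref{harnack}]
Suppose that $V_k\to q|\R^n|$ and $a(X_k,1/400)>k\,a(0,1/800)$, with $|X_k|<1/4$. Let $p$ be a large constant, chosen below. For $X\in\spt V_k\cap B_{3/2}$ and $0<\sigma\le4$, put $b=|X|-\frac12$ and
\[
\ell_\sigma(X)=\tfrac1{100}\sqrt{b^2+\sigma^2},\qquad\Psi_\sigma(X)=\e_k\big(\sqrt{b^2+\sigma^2}+b\big)^p.
\]
Choose $\e_k\to0$ so that $a(X,1/20)\le2^{-p}\e_k$ for all such $X$. Then
\begin{equation}\label{barrier}
a(X,\ell_\sigma(X))\le\Psi_\sigma(X)
\end{equation}
holds if $\sigma\ge1$ or $|X|\ge3/4$. It fails at $X_k$ for small $\sigma$. Choose $(X,\sigma)$ at which it fails, with $\sigma$ so near the supremum of such values that it holds everywhere for all parameters at least $(1+1/p)\sigma$. Then for all $Y\in\spt V_k\cap B_{3/2}$,
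\begin{equation}\label{barrier2}
a(Y,\ell_\sigma(Y))\le e^2\Psi_\sigma(Y).
\end{equation}

Let $r=\ell_\sigma(X)$. Using \eqref{barrier} at $X$ with larger parameters, we get $a(X,\rho)\le\e_k(200\rho)^p$ for $2r\le\rho\le1/50$. By Lemma~\ref{tilt}, the rescalings of $V_k$ at $(X,r)$ subconverge in $B_{40}$ to $q'|\R^n|$, with $1\le q'\le q$.

On $B_{40r}(X)$ we have $\ell_\sigma\ge r/2$ and $\Psi_\sigma\le C_p\Psi_\sigma(X)$, because $\partial_b\log\Psi_\sigma=p/(100\ell_\sigma)$. By \eqref{barrier2} and Lemma~\ref{discs}(c), Theorem~\ref{blowup} applies with $E_k=\Psi_\sigma(X)/r\to0$ and $K=\emptyset$. Since \eqref{barrier} fails at $X$, parts (a) and (b) of that theorem give, for large $k$,
\[
\Psi_\sigma(X)\le C_1a(Y,r/10)\qquad\text{for all }Y\in\spt V_k\text{ with }|Y-X|\le2r.
\]
The constant $C_1$ does not depend on $p$.

If $|X|>2r$, choose $Y$ with $|Y|\le|X|-r$. Then $\Psi_\sigma(Y)\le e^{-p/200}\Psi_\sigma(X)$, which contradicts \eqref{barrier2} once $p$ is large. So $|X|\le2r$, and we may take $Y=0$. Since $r/10\le1/800$,
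\[
a(X_k,1/400)\le e^2\Psi_\sigma(X_k)\le C\e_k\sigma^{2p}\le C\Psi_\sigma(X)\le Ca(0,1/800).
\]
This is a contradiction.
\end{proof}

Chains of small balls and Lemma~\ref{discs}(c) give the following.

\begin{corollary}\label{chain}
Let tame varifolds $V_k$ converge to $q|\Omega|$, let $\spt V_k\ni Y_k\to y\in\Omega$, and fix a small $r>0$. Over each compact subset of $\Omega$, $\spt V_k$ lies within $O(a(Y_k,r))$ of a minimal graph. In particular, if $a(Y_k,r)=0$, then $V_k$ is $q$ times a minimal graph there for large $k$.
\end{corollary}

\section{The Junction Theorem: Part I}\label{reif-sec}

Fix $\Theta_0$. From now on $K=\{\Theta\ge\Theta_0\}$, and $V$ is tame off $K$. We write $K_k$ for the corresponding set of $V_k$.

\begin{lemma}\label{nogaps}
If $V_k$ converges to a book of density $\Theta_0$, then $K_k$ converges locally to its axis $\Pi$.
\end{lemma}
\begin{proof}
Limit points of $K_k$ lie on $\Pi$, by upper semicontinuity of density. Suppose that along a subsequence $K_k$ misses a ball $B_{4\rho}$ centred at $0\in\Pi$. Write $X=(x,y)\in\Pi^\perp\times\Pi$. For small $\sigma$ and large $k$, tameness and Cauchy--Schwarz give
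\[
\int_{\{|x|<\sigma,\,|y|<\rho\}}|A|\,d\|V_k\|\le C\sqrt\sigma.
\]
For almost every $y$, the slice of $\spt V_k$ by the disc $\{|x|<\sigma\}\times\{y\}$ misses $\sing V_k$ and is a properly embedded curve. By the coarea formula, for most $y$ the total variation of $\pm\nu$ along this slice is $O(\sigma^{1/4})$. By Lemma~\ref{LA}, for most $y$ the slice also has a point near each $H_j\cap\{|x|=\sigma/2\}$, with tangent plane close to $H_j$. The component through this point is therefore close to the whole diameter in the direction of $H_j$. Two of the $H_j$ are not parallel. The two corresponding components are distinct and cross, contradicting embeddedness.
\end{proof}

\begin{hypotheses}\label{hyp}
The metric is $\e$-close to the Euclidean one in $B_{100}$, and the mass ratio of $V$ in every ball with centre in $B_{50}$ and radius at most $50$ is at most $\Theta_0+\e$.
\end{hypotheses}

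By monotonicity, as $\e\to0$, any limit of rescalings at points of $K$ is a cone of density $\Theta_0$ about each limit point of $K$.

Lemma~\ref{good} below provides an exponent $\beta_2=\beta_2(n,\Theta_0)>0$. Fix a positive $\beta<\beta_2$, with $\beta<\beta_0/3$ for all multiplicities $q\le\Theta_0$. Then fix $\eta=\eta(n)$ small, $L$ large, and $\e$ small, in this order. For $Z\in K\cap B_{10}$ and $r\le1$, call $B_r(Z)$ a \emph{junction ball} if
\begin{itemize}
\item[(i)] $K$ is $\eta$-flat in $B_\rho(Z)$ for $r/L\le\rho\le r$;
\item[(ii)] $0<a(Z,r)\le L^{1+\beta}a(Z,r/L)$.
\end{itemize}

\begin{lemma}\label{start}
In either case of Theorem~\ref{junction}, some rescaling of the varifold satisfies Hypotheses~\ref{hyp} and has a junction ball centred in $B_1$.
\end{lemma}
\begin{proof}
In case (b), the mass ratios of the book are at most $\Theta_0$, and (i) follows from Lemma~\ref{nogaps}. Let $\theta>0$ be the thickness of the book in $B_1$. For bounded $Z_k\in K_k$ and fixed $\rho$ we have $a(Z_k,\rho)\to\theta\rho$. Indeed, discs for the approximating metrics subconverge to Euclidean discs. Conversely a Euclidean disc is planar or has gradient less than 1, and on a smaller ball it is a limit of such discs. This gives (ii).

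In case (a), let $Z$ be the singular point. We claim that there are $z_k\in K$, converging to a point, and $r_k\to0$, such that the rescalings at $(z_k,r_k)$ converge to a hyperplane of multiplicity $\Theta_0$ and
\begin{equation}\label{doubling}
0<a(z_k,r_k)\le Ca(z_k,r_k/8).
\end{equation}
Grant this, and blow up with $E_k=a(z_k,r_k)/r_k$. By Theorem~\ref{blowup}(a) the blow-up is nonzero, and its set $K$ contains 0. By Proposition~\ref{homog}, it has rescalings arbitrarily close to a crossing. A crossing has $S(0,2)=2LS(0,1/L)$. So Theorem~\ref{blowup}(a) yields a junction ball, provided $L^\beta$ is large compared with the constants in that theorem.

To prove the claim put $e(z,r)=a(z,r)/r$. Suppose first that there are $K\ni z_k\to Z$ and $r_k\to0$ with $e(z_k,r_k)\to0$ and $e(z_k,r_k/8)>e(z_k,r_k)/2$. The limit is then a cone contained in a disc, hence a plane, and the claim follows.

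Otherwise $e(z,r/8)\le e(z,r)/2$ whenever $z\in K$ and $|z-Z|$, $r$ and $e(z,r)$ are small. Start at a scale where $V$ is very close to the tangent plane $P$ at $Z$. Then $e(z,r)$ decays geometrically for all $z\in K$ near $Z$. So all tangent cones at such $z$ are planes, of multiplicity $\Theta_0$. By Lemma~\ref{tilt}, $V$ stays close to $\Theta_0|z+P|$ at all smaller scales about $z$.

If $\spt V\subset K$ near $Z$, Allard's theorem applied to $V/\Theta_0$ makes $Z$ regular. So there is $Y\in\spt V\setminus K$ close to $Z$. Let $z$ be a nearest point of $K$, and $d=|Y-z|$. Then $Y-z$ is nearly parallel to $P$. For $\rho\le d$ choose $X_\rho\in\spt V$ nearest to $z+\rho(Y-z)/d$. In $B_{\rho/2}(X_\rho)\subset B_d(Y)$, the varifold is tame and close to a plane of multiplicity $\Theta_0$.

Put $f(\rho)=a(X_\rho,\rho/3200)$. It is positive, since otherwise $X_\rho\in K$ by the constancy theorem. Theorem~\ref{harnack} gives $f(1.01\rho)\le Cf(\rho)$. So $a(z,\rho)$ is bounded below by a power of $\rho$. Hence \eqref{doubling} holds with $z_k=z$ along some sequence of radii.
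\end{proof}

\begin{lemma}\label{iterate}
Under Hypotheses~\ref{hyp}, if $B_r(Z)$ is a junction ball with $|Z|<9$, then so is $B_{r/L}(Z')$ for every $Z'\in K\cap B_{r/L}(Z)$.
\end{lemma}
\begin{proof}
Take counterexamples with $\e\to0$ and rescale $B_r(Z)$ to $B_1$. By (i), the limit cone has $n-1$ translation symmetries. If it is a book, argue as in case (b) above. If it is a plane, blow up with $E_k=a(0,1)$. By (ii) and Theorem~\ref{blowup}(a), $0<S(0,1/2)\le CL^{1+\beta}S(0,2/L)$. Apply Corollary~\ref{persist} with $\eta/4$ and with $C_1$ large compared with the constants of Theorem~\ref{blowup}; this fixes $L$. Since $K_k$ converges to the set $K$ of the blow-up, Theorem~\ref{blowup}(a) gives (i) and (ii) for $B_{1/L}(Z')$ when $k$ is large.
\end{proof}

Iterating, we obtain a ball $U$, centred on $K$, such that for all $Z\in K\cap U$ and all sufficiently small $r$, uniformly in $Z$,
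\begin{equation}\label{reif}
K\text{ is $\eta$-flat in }B_r(Z),\qquad a(Z,r)\ge c_Zr^{1+\beta}\quad\text{with }c_Z>0.
\end{equation}
It remains to find a classical singularity in $U$. All balls below are small and lie well inside $U$.

\section{The Junction Theorem: Part II}

For $Z\in K$ use normal coordinates $X$ centred at $Z$, and let $V_{Z,r}$ be the rescaling of $V$ by $1/r$. Put
\[
W(Z,r)=\frac1{\omega r^n}\int\phi(|X|/r)\,d\|V\|-\Theta_0+r^2.
\]
The monotonicity formula has metric errors $O(\e r^2)$. It gives $W\ge0$ and
\begin{equation}\label{mono}
r\,\partial_rW\ge r^2+cr^{-n-2}\int_{B_{r/2}}(X\cdot\nu)^2\,d\|V\|.
\end{equation}
Let $\mathbf d$ be the distance between weights obtained by testing with $f\in C^1_c(B_{1/2})$, $|Df|\le1$. By stationarity,
\[
r\,\partial_r\int f\,d\|V_{Z,r}\|=-\int(Df\cdot\nu)(X\cdot\nu)\,d\|V_{Z,r}\|+O(r^2).
\]
So \eqref{mono} and Cauchy--Schwarz give
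\begin{equation}\label{drift}
\mathbf d(V_{Z,\rho},V_{Z,r})\le C\sqrt{W(Z,r)\log(r/\rho)}\qquad(\rho<r).
\end{equation}

For an $(n-1)$-plane $\Pi$ through $Z$, write $X=(x,y)\in\Pi^\perp\times\Pi$, and let $\nu_y$ be the component of $\nu$ along $\Pi$. Define
\[
T(Z,r)^2=\inf_\Pi\ r^{-n}\int_{B_r(Z)}\big(|\nu_y|^2+r^{-2}(x\cdot\nu)^2\big)\,d\|V\|.
\]
Let $Z_0=Z$ and $Z_1,\dots,Z_{n-1}\in K\cap B_r(Z)$ be uniformly affinely independent at scale $r$. Such points exist by \eqref{reif}. Take $\Pi$ through them. The functions $(X-Z_i)\cdot\nu$ control $r\nu_y$ and $x\cdot\nu$, so \eqref{mono} gives
\begin{equation}\label{lower}
T(Z,r)^2+r^2\le C\sum_{i=0}^{n-1}\big(W(Z_i,16r)-W(Z_i,8r)\big).
\end{equation}

\begin{lemma}\label{upper}
$W(Z,r)\le C\big(T(Z,4r)^2+r^2\big)$, with $C=C(n,\Theta_0)$.
\end{lemma}
\begin{proof}
Let $Q^2=T(Z,4r)^2+r^2$ and rescale $r$ to 1. Since $W$ is bounded, it suffices to treat a sequence with $Q\to0$. The limit is a plane or a book, invariant along $\Pi$, of density $\Theta_0$.

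Write $\rho=|x|$ and $f(\rho,y)=\phi(|X|)$. Choose $\chi\in C_c^\infty(\frac12,1)$ with integral 1, and put
\[
f_0=\chi(\rho)\int_0^\infty f(\rho',y)\,d\rho',\qquad h=\rho^{-1}\int_0^\rho(f-f_0)\,d\rho'.
\]
Then $h$ is compactly supported and $|\partial_\rho h|\le C\rho$. In the Euclidean metric,
\[
\dv_V(hx)=f-f_0+h|\nu_y|^2-(x\cdot\nu)(Dh\cdot\nu).
\]
Hence $\int f\,d\|V\|=\int f_0\,d\|V\|+O(Q^2)$.

On the support of $f_0$, the map $(x,y)\mapsto(|x|,y)$ has Jacobian $1-O(|\nu_y|^2+(x\cdot\nu)^2)$ on $V$. Apply Lemma~\ref{LA} in finitely many balls along the limiting half-planes. It shows that this map has multiplicity $2\Theta_0$ off a set of measure and mass $O(Q^2)$. Thus $\int f_0\,d\|V\|=2\Theta_0\int_{\rho>0}f_0\,d\rho\,dy+O(Q^2)=\Theta_0\omega+O(Q^2)$.
\end{proof}

\begin{lemma}\label{good}
There are $\beta_1,\beta_2\in(0,1)$ and $C$, depending only on $n,\Theta_0$, such that every ball $B_\rho(Z)$ with $Z\in K$ contains a point $z\in K$ with
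\[
W(z,t)\le C(t/\rho)^{\beta_1}\qquad\text{for }t\le\rho.
\]
At $z$ there is a unique tangent cone $\C_z$. It satisfies $\mathbf d(V_{z,t},\C_z)\le C(t/\rho)^{\beta_1/2}$, and $\spt V\cap B_{t/4}(z)$ lies within $Ct(t/\rho)^{\beta_2}$ of it.
\end{lemma}
\begin{proof}
Every compact subset of $\R^{n+1}$ carries a doubling measure, with constant depending only on $n$ \cite{VK}. Let $\mu$ be such a measure on $K\cap\overline U$. Put $\mathcal D=W(\cdot,16r)-W(\cdot,r/4)\ge0$. In \eqref{lower}, each $Z_i$ with $i\ge1$ may be averaged over a ball of radius $cr$ centred on $K$. With Lemma~\ref{upper}, this gives for $Y\in K$
\[
W(Y,r/4)\le C\mathcal D(Y)+\frac C{\mu(B_r(Y))}\int_{B_r(Y)}\mathcal D\,d\mu.
\]
Integrate over $B_R(Z)$. By doubling, $\int_{B_R(Z)}W(\cdot,r/4)\,d\mu\le C\int_{B_{R+r}(Z)}\mathcal D\,d\mu$. Since $W\ge0$, it follows that
\[
\int_{B_R(Z)}W(\cdot,r/4)\,d\mu\le\frac C{C+1}\int_{B_{R+r}(Z)}W(\cdot,16r)\,d\mu.
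\]
By iteration, the mean of $W(\cdot,t)$ over $B_{\rho/2}(Z)$ is at most $C(t/\rho)^{2\beta_1}$ for some $\beta_1\in(0,1)$. So $\sum_i2^{i\beta_1}W(\cdot,2^{-i}\rho)$ has bounded mean, which yields $z$. Summing \eqref{drift} over dyadic scales gives the estimate for $\mathbf d$. The lower bound on mass ratios then gives the last assertion, with $\beta_2=\beta_1/(2n+2)$.
\end{proof}

Call $z\in K\cap U$ \emph{good} if $W(z,t)=O(t^{\beta_1})$ as $t\to0$. At a good point $\C_z$ has density $\Theta_0$, and by \eqref{lower} it has $n-1$ translation symmetries. If it were a plane, then $a(z,t)=O(t^{1+\beta_2})$, contradicting \eqref{reif}. So it is a book.

\emph{Fix a good point $z$ for which the number $p$ of distinct half-hyperplanes of $\C=\C_z=\sum_{j=1}^pq_j|H_j|$ is largest.} This is possible because $p\le2\Theta_0$.

Let $w_j$ be the unit vector in $H_j$ normal to the axis. Fix $\sigma_0>0$ much smaller than the angles between the $H_j$. When $V_{Z,\rho}$ is close to $\C$, choose $X\in\spt V$ nearest to $Z+\rho w_j$ and put
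\[
b_j(Z,\rho)=a(X,\sigma_0\rho).
\]
By Corollary~\ref{chain}, the values of $b_j$ at pairs with comparable radii, whose centres are a bounded multiple of that radius apart, are comparable.

\begin{proposition}\label{single}
$b_j(z,\rho)=0$ for every $j$ and all small $\rho$.
\end{proposition}
\begin{proof}
Suppose this fails for $b=b_j$. By comparability, $b(z,\rho)\ge\rho^P$ for some $P$ and all small $\rho$. We identify $H_j$ with $\{x_n>0\}\subset\R^n$.

\emph{Step 1: the cone persists over a long range of scales.} Let $r$ be small and $r_*=\exp(-r^{-\beta_1/4})$. The mass ratios of $\C$ are at most $\Theta_0$. So Lemma~\ref{good} gives $W(Z,r)\le Cr^{\beta_1/2}$ for all $Z\in K\cap B_r(z)$. By \eqref{drift} and Lemma~\ref{nogaps},
\begin{equation}\label{range}
V_{Z,\rho}\to\C\quad\text{as }r\to0,\text{ uniformly for }Z\in K\cap B_r(z),\ r_*\le\rho\le r.
\end{equation}
The convergence holds on all of $\R^{n+1}$, because the limits are cones. The rescaled sets $K$ converge to the axis. By Corollary~\ref{chain} and Theorem~\ref{blowup}, we may blow up the part of $V_{Z,\rho}$ near $H_j$ by any $E\ge b(Z,\rho)/\rho$ with $0<E\to0$. The result is a proper blow-up on the open half-space, with empty set $K$.

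\emph{Step 2: decay towards the axis.} There is $\Lambda_1$ such that, for small $r$,
\begin{equation}\label{onestep}
\frac{b(Z,\rho)}{\sqrt\rho}\le\frac12\sup\Big\{\frac{b(Z',\rho')}{\sqrt{\rho'}}:\ |Z'-Z|\le\Lambda_1\rho,\ \Lambda_1^{-1}\le\frac{\rho'}\rho\le\Lambda_1\Big\},
\end{equation}
provided all these pairs lie in the range \eqref{range}. Otherwise let $\Lambda_1\to\infty$ and $r\to0$, and blow up by $b(Z,\rho)/\rho$. We would obtain a nonzero subharmonic $u$ on the half-space with $0\le u\le C\sqrt{x_n}$. This contradicts the Phragm\'en--Lindel\"of principle.

For $B_\rho(Z)\subset B_r(z)$ define
\[
b^*(Z,\rho)=\sup\{b(Z',\rho'):Z'\in K,\ \rho'\ge r_*,\ |Z'-Z|+\rho'\le\rho\}.
\]
Over the same pairs, nearly maximize $b(Z',\rho')\sqrt{d'/\rho'}$, where $d'=\rho-|Z'-Z|-\rho'$. By \eqref{onestep}, a pair that nearly attains the supremum has $\rho'\ge cd'$ or $\rho'\le\Lambda_1r_*$. Since $b(Z',\rho')\le\rho'$, the supremum is at most $C(b^*(Z,\rho)+\sqrt{r_*})$. So if $b^*(Z,\rho)\ge\sqrt{r_*}$, then
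\begin{equation}\label{bdry}
b(Z',\rho')\le C\sqrt{\rho'/\rho}\ b^*(Z,\rho)\qquad\text{whenever }|Z'-Z|+\rho'\le0.9\rho.
\end{equation}

Take a sequence of such pairs $(Z,\rho)$ with $r\to0$, and blow up by $b^*(Z,\rho)/\rho$. By \eqref{bdry} and Lemma~\ref{reflect}, the reflected limit is a bounded proper blow-up on $B_{1/2}$, with $K=\{x_n=0\}$. Suppose the rescaled points $Z'\in K$ converge to $y$, and $B_{2\sigma}(y)\Subset B_{1/2}$. Then Theorem~\ref{blowup}(a) and \eqref{bdry} give
\begin{equation}\label{compare}
cS(y,\sigma/2)\le\liminf\frac{b^*(Z',\sigma\rho)}{b^*(Z,\rho)}\le\limsup\frac{b^*(Z',\sigma\rho)}{b^*(Z,\rho)}\le CS(y,2\sigma).
\end{equation}

\emph{Step 3: almost linear growth.} Let $L_1$ be large enough for Corollary~\ref{persist}, with $C_1$ large compared with the constants in \eqref{bdry} and \eqref{compare}. Call $(Z,\rho)$ \emph{nondegenerate} if
\[
\sqrt{r_*}\le b^*(Z,\rho)\le L_1^{1+\beta}b^*(Z,\rho/L_1).
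\]
For small $r$, a nondegenerate pair satisfies, for all $Z'\in K\cap B_{\rho/L_1}(Z)$,
\begin{equation}\label{nondeg}
b(Z,\rho)\ge cb^*(Z,\rho),\qquad cb^*(Z,\rho)\le b^*(Z',\rho/L_1)\le L_1^{1+\beta}b^*(Z',\rho/L_1^2).
\end{equation}
Indeed, blow up any sequence of nondegenerate pairs as in Step 2. By \eqref{compare} the limit is nonzero and satisfies the hypothesis of Corollary~\ref{persist}. Corollary~\ref{chain} then gives the first inequality. Corollary~\ref{persist} and \eqref{compare} give the others.

Since $r^{2P}\le b^*(z,r^2)\le b^*(z,r)\le r$, there is $\rho\in[r^2,r]$ with $b^*(z,\rho)\le Cb^*(z,\rho/8)$, where $C$ is independent of $r$. The corresponding blow-up is nonzero. By Proposition~\ref{homog} it has rescalings at boundary points arbitrarily close to a crossing. By \eqref{compare}, along a sequence $r\to0$ there are therefore nondegenerate pairs $(Z,\rho_1)$ with $\rho_1\ge cr^2$ and $b^*(Z,\rho_1)\ge cr^{2P}$.

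\emph{Step 4: the contradiction.} Let $z'$ be the good point that Lemma~\ref{good} provides in $B_{\rho_1/L_1}(Z)$. Fix a large $P'$, and let $t=L_1^{-i}\rho_1$ be comparable to $r^{P'}$. Since $r_*$ is smaller than every power of $r$, we may iterate \eqref{nondeg} at $z'$ down to the radius $t$. This gives
\[
b(z',t)\ge cr^{2P}t^{1+\beta}.
\]
By \eqref{range} and Lemma~\ref{good}, $V_{z',t}$ is close both to $\C$ and to $\C_{z'}$. So $\C_{z'}$ has a half-hyperplane near each of $H_1,\dots,H_p$. By maximality of $p$, it has exactly one near each. Lemma~\ref{good} and Lemma~\ref{discs}(b) now give
\[
b(z',t)\le Ct(t/r^2)^{\beta_2}.
\]
Hence $t^{\beta_2-\beta}\ge cr^{2P+2}$. Since $\beta<\beta_2$, this is false for large $P'$ and small $r$.
\end{proof}

\section{The Junction Theorem: Part III}\label{decay-sec}

We keep $z$ and $\C$ as above. Put $W^*(Z,r)=\sup_{K\cap B_r(Z)}W(\cdot,r)$. It tends to 0 as $(Z,r)\to(z,0)$.

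Suppose that all $b_j(Z,r)$ vanish, that $Z'\in K\cap B_r(Z)$, and that $V_{Z',\rho}$ stays close to $\C$ for $t\le\rho\le r$. Apply Corollary~\ref{chain} at successive scales. It shows that all $b_j(Z',\rho)$ vanish in this range. It also shows that in $B_\rho(Z')$, at distance at least $\rho/100$ from $K$, we have $V=\sum q_j|M_j|$ with each $M_j$ a nearly flat minimal graph over $H_j$.

\begin{lemma}\label{decay}
There is $C$ such that for each small $\lambda>0$ there is $\e_1>0$ with the following property. If $Z\in K\cap B_{\e_1}(z)$, $r<\e_1$, $\mathbf d(V_{Z,r},\C)<\e_1$, and all $b_j(Z,r)$ vanish, then $W^*(Z,\lambda r)\le C\lambda^2W^*(Z,r)$.
\end{lemma}
\begin{proof}
Take a sequence with $\e_1\to0$, and put $E^2=W^*(Z,r)\to0$. Use normal coordinates at $Z$ and rescale $r$ to 1. Since $E\ge r$, the metric is Euclidean up to $O(E^2)$. Let $d=\dist(\cdot,K)$.

\emph{Step 1: the linear limit.} For $Z'\in K\cap B_{1/2}$ and $E^{10}\le\rho\le1/16$, \eqref{lower} gives $T(Z',\rho)\le CE$, and \eqref{drift} gives $V_{Z',\rho}\to\C$. So $V=\sum q_j|M_j|$ in $B_{1/20}\cap\{d>E^9\}$. The components of $\nu_y$ and the function $x\cdot\nu$ in the definition of $T$ solve the Jacobi equation up to metric errors, and their gradients determine $A$. Interior estimates therefore give
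\begin{equation}\label{curv}
|A|\le CE/d\quad\text{on }M_j.
\end{equation}
Integrate \eqref{curv} along curves in $M_j$ that move away from $K$. We find a hyperplane $P_j\ni0$, with unit normal $\mathbf n_j$, such that $|\nu-\mathbf n_j|\le CE\log(2/d)$ on $M_j$. Integrate again. On $M_j\cup K$, the function $E^{-1}X\cdot\mathbf n_j$ has modulus of continuity $C\rho\log(2/\rho)$, up to an error $O(E^8)$.

In particular $K$ lies within $CE$ of each $P_j$. Let $\Pi$ be spanned by $n-1$ uniformly independent points of $K$. After rotating each $P_j$ by $O(E)$, we may assume $\Pi\subset P_j$. The $\mathbf n_j$ span $\Pi^\perp$, uniformly along the sequence, so $K$ lies within $CE$ of $\Pi$.

Let $(\rho,y)$ be coordinates on the half of $P_j$ near $H_j$, with $\rho$ the distance to $\Pi$. Along a subsequence, the heights of $M_j$ divided by $E$ converge, smoothly in $\{\rho>0\}$, to bounded harmonic functions $h_j$ on a fixed half-ball. These are continuous up to $\Pi$. The displacements of $K$ from $\Pi$, divided by $E$, converge to a map $\gamma$ with values in $\Pi^\perp$. We have
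\[
h_j(0,y)=\gamma(y)\cdot\mathbf n_j,\qquad\gamma(0)=0,\qquad|Dh_j|\le C\log(2/\rho).
\]
Since $K$ is $\eta$-flat at all scales, a covering argument gives $\|V\|(\{d<\sigma\})\le C\sigma^{1/2}$ in our ball. Sum the bounds above over dyadic values of $d$, and use the mass bound on $\{d\le E^9\}$. For fixed small $\sigma$, eventually
\begin{equation}\label{tube}
\int_{\{|x|<\sigma\}}\big(|\nu_y|^2+(x\cdot\nu)^2\big)\,d\|V\|\le CE^2\sigma^{1/4}.
\end{equation}

\emph{Step 2: balancing.} Let $e\in\Pi^\perp$. Let $\zeta(\rho,y)$ be a smooth test function, independent of $\rho$ near $\rho=0$, with $\int\zeta(0,y)\,dy=0$. Use the field $\zeta(|x|,y)e$ in the first variation. In $\{|x|<\sigma\}$ its divergence is $O(|\nu_y|+E^2)$, which contributes $O(E\sigma^{1/8})$ by \eqref{tube}. On the rest of $M_j$, the term of order zero is a multiple of $\int\partial_\rho\zeta\,d\rho\,dy=0$. The term of order $E$ is $E(e\cdot\mathbf n_j)\int_{\rho>\sigma}Dh_j\cdot D\zeta$. Divide by $E$, pass to the limit, and let $\sigma\to0$:
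\[
\int D\mathbf h\cdot D\zeta=0,\qquad\text{where }\mathbf h=\sum_jq_jh_j\mathbf n_j.
\]
By density this holds for all test functions with $\int\zeta(0,y)\,dy=0$. So the harmonic function $\mathbf h$ has constant normal derivative on $\Pi$. By reflection it is smooth up to $\Pi$, with uniform bounds. On $\Pi$ we have $\mathbf h=(\sum q_j\mathbf n_j\otimes\mathbf n_j)\gamma$, and this matrix is invertible on $\Pi^\perp$. So $\gamma$ is smooth, and each $h_j$ has uniformly bounded second derivatives near 0, up to the boundary.

\emph{Step 3: improvement.} Let $Z'\in K\cap B_\lambda$, with limit $y'\in\Pi$. Estimate $T(Z',4\lambda)$ using the plane through $Z'$ spanned by the vectors $e'=e+E\,D\gamma(0)e$, $e\in\Pi$. At a point $X\in M_j$ over $x'=(\rho,y)$, with $\rho\ge\sigma$ and $|x'|\le6\lambda$, we have
\begin{align*}
E^{-1}\nu\cdot e'&\to D_eh_j(0)-D_eh_j(x')=O(\lambda),\\
E^{-1}\nu\cdot(X-Z')&\to h_j(x')-h_j(y')-Dh_j(x')\cdot(x'-y')=O(\lambda^2).
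\end{align*}
By \eqref{tube}, the region $\{|x|<\sigma\}$ is negligible as $\sigma\to0$. Hence $\limsup E^{-1}T(Z',4\lambda)\le C\lambda$. Lemma~\ref{upper} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{junction}]
Choose $\lambda$ with $C\lambda^2\le\lambda^{2\alpha}$, and then $r$ small. By Proposition~\ref{single}, Lemma~\ref{decay} applies at $(Z,r)$ for every $Z\in K\cap B_r(z)$. It can be applied at all the radii $\lambda^ir$ in turn. Indeed, the geometric decay of $W^*$ and \eqref{drift} keep $V_{Z,\rho}$ within $\e_1$ of $\C$, and so the $b_j$ remain zero.

Thus $W^*(Z,\rho)\le C\rho^{2\alpha}$, and $T(Z,\rho)\le C\rho^\alpha$ by \eqref{lower}. Near $z$ we now have $V=\sum q_j|M_j|$ on the whole complement of $K$, with the $M_j$ disjoint. The argument for \eqref{curv} gives $|A|\le Cd^{\alpha-1}$. So the normal of $M_j$ is $\alpha$-H\"older up to $K$. By Whitney's extension theorem, $M_j\cup K$ lies in a $C^{1,\alpha}$ hypersurface $\widetilde M_j$.

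Two of the $\widetilde M_j$ are transverse, so $K$ lies in a $C^{1,\alpha}$ submanifold of dimension $n-1$. By \eqref{reif} and Reifenberg's theorem, $K$ is a topological $(n-1)$-disc near $z$, so it coincides with this submanifold there. Finally $M_j$ is open and closed in $\widetilde M_j\setminus K$, and it is tangent to the half-hyperplane $H_j$ at $z$. So it is one side of $K$ in $\widetilde M_j$. Hence $z$ is a classical singularity with tangent cone $\C$.
\end{proof}

\section{The Regularity and Compactness Theorem}\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider sequences in $\cS$ with locally bounded masses. Let $\overline\cS$ consist of their limits in $N$, together with the limits in $\R^{n+1}$ of their rescalings at convergent centres and radii tending to 0. By a diagonal argument, $\overline\cS$ contains all tangent cones of its members. Call a singular point \emph{bad} if one of its tangent cones is a plane or a book. Let $\Theta_0\in\frac12\mathbf N\cup\{\infty\}$ be the least density of a bad point of a member of $\overline\cS$.

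Let $V\in\overline\cS$. A non-planar tangent cone of density less than $\Theta_0$ is not a book. Nor can it have exactly $n-2$ translation symmetries. It would then be regular off its axis, so its link would consist of disjoint great circles in $\mathbf S^2$, hence of a single one. By Almgren's stratification \cite{Alm}, $\sing V\cap\{\Theta<\Theta_0\}$ has dimension at most $n-3$, and it is empty if $n=2$.

If $V\in\cS$, then ($\cS$2) applies in small balls $U\Subset\{\Theta<\Theta_0\}$. The multiplicity is locally constant on $\reg V$, and an $\H^{n-2}$-null set can be cut off with arbitrarily small energy. So
\begin{equation}\label{ambient}
\delta\int_{\reg V}|A|^2\zeta^2\,d\|V\|\le\int(|\nabla\zeta|^2+\Lambda\zeta^2)\,d\|V\|\qquad\text{for all }\zeta\in C^1_c(U).
\end{equation}
The same cutoff shows that $V$ is a curvature varifold in $U$ in the sense of \cite{Hut}. For such varifolds the weighted $L^2$ norm of the curvature is lower semicontinuous \cite{Hut}. Since density is upper semicontinuous, \eqref{ambient} passes to all members of $\overline\cS$, with $\Lambda=0$ for the Euclidean ones. Thus every member of $\overline\cS$ is locally tame in $\{\Theta<\Theta_0\}$, with $\Gamma$ determined by $\delta$, $\Lambda$ and the mass bound.

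Suppose $\Theta_0<\infty$. Then $\overline\cS$ contains a book of density $\Theta_0$, either directly or by Theorem~\ref{junction}(a). This book is a limit of rescaled members of $\cS$. By Theorem~\ref{junction}(b) these have classical singularities, contradicting ($\cS$3). So $\Theta_0=\infty$: there are no bad points, and \eqref{ambient} holds in all small balls.

If $\overline\cS$ contains no non-planar cone, all its members are regular. Otherwise choose a non-planar cone $\C'\times\R^{n-k}$ in $\overline\cS$ with $k$ least. Its tangent cones off the axis have more symmetries, so they are planes, and $\C'$ is regular away from 0. As above, $k\ge3$. The link of $\C'$ is not totally geodesic, since any two equators meet. By \eqref{ambient}, $\C'$ is $\delta$-stable.

We now use the $\delta$-stable form of Simons' theorem \cite{HLW}: \emph{a $\delta$-stable minimal hypercone in $\R^{k+1}$ with smooth link is flat if $\delta>(k-2)^2/(4(k-1))$.} It gives $k\ge n_\delta$. So every tangent cone at a singular point of a member of $\overline\cS$ has at most $n-n_\delta$ translation symmetries. The set of such points is empty if $n<n_\delta$. Otherwise it has dimension at most $n-n_\delta$ \cite{Alm} and is countably $(n-n_\delta)$-rectifiable \cite{NV}.

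Finally, by Allard's compactness theorem, a sequence in $\cS$ with locally bounded masses subconverges to a stationary integral varifold $V\in\overline\cS$. It satisfies ($\cS$2) by \eqref{ambient}, and ($\cS$3) because $\dim_\H\sing V\le n-3$.
\end{proof}

\end{document}
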